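\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title[Quasilinear NLS: scattering for large data]{Quasilinear NLS on the line:\\ uniform bounds and scattering for large data}
\author{Claude}
\date{Autonomous unpublished manuscript}
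\begin{abstract}
We study Galilean-invariant quasilinear Schr\"odinger equations on the line, a class that contains the superfluid film equation. Under a defocusing condition, we show that $H^2$ data of any size, with no spatial weights, give rise to global solutions that are bounded in $H^2$ for all time and belong to $L^6_{t,x}$. If the semilinear part of the equation has no cubic term, these solutions scatter in the energy space. The main tool is an interaction Morawetz inequality for the energy density.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the long-time behavior of solutions $u:\R_t\times\R_x\to\C$ to the quasilinear Schr\"odinger equation
\begin{equation}\label{qnls}
\left\{\begin{array}{l}
iu_t+u_{xx}+\big(2\kappa(\rho)\rho_{xx}+\kappa'(\rho)\rho_x^2\big)u=g(\rho)u,\qquad \rho:=|u|^2,\\
u(0,x)=u_0(x).
\end{array}\right.
\end{equation}
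The functions $\kappa,g\in C^\infty([0,\infty))$ are real-valued, and $g(0)=0$. Writing $G(\rho):=\int_0^\rho g$, the conserved mass and energy are
\[
M[u]:=\int_\R\rho\,dx,\qquad E[u]:=\int_\R|u_x|^2+\kappa(\rho)\rho_x^2+G(\rho)\,dx .
\]
The Madelung transform turns \eqref{qnls} into the Euler--Korteweg system for a capillary fluid, here with vacuum at infinity.

The strength of the dispersion at density $\rho$ is measured by
\[
a(\rho):=\sqrt{1+4\rho\kappa(\rho)}.
\]
We make two assumptions. The first says that the dispersion is nondegenerate and that mass and energy control the amplitude:
\begin{equation}\tag{H1}\label{H1}
1+4\rho\kappa(\rho)>0\quad\text{for }\rho\geq0,\qquad \int_0^\infty a(\rho)\,d\rho=\infty .
\end{equation}
The second is a defocusing condition on the capillary stress and on the pressure:
\begin{equation}\tag{H2}\label{H2}
2a(\rho)+\rho a'(\rho)>0,\qquad \Pi(\rho):=\rho g(\rho)-G(\rho)\geq0\qquad\text{for }\rho\geq0 .
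\end{equation}
The model case is $\kappa=\frac12$, which gives the superfluid film equation of \cite{Kurihara},
\begin{equation}\label{film}
iu_t+u_{xx}+u\,\partial_x^2|u|^2=g(|u|^2)u .
\end{equation}
Here both assumptions hold for every nondecreasing $g$, including $g=0$. They also hold, for such $g$, when $a=(1+\rho)^{-1/2}$; this is the quasilinear term in the relativistic model of \cite{BHS}.

\begin{definition}[Solution]
Let $I\ni0$ be an interval. A \emph{solution} on $I$ is a function $u\in C(I;H^1)\cap L^\infty_{\mathrm{loc}}(I;H^2)$ that satisfies \eqref{qnls} in the sense of distributions. It is \emph{smooth} if it belongs to $C^\infty(I;H^k)$ for every $k$, and \emph{global} if $I=\R$. A global solution \emph{scatters in $H^s$} if $U(-t)u(t)$ converges in $H^s$ as $t\to\pm\infty$, where $U(t):=\exp(it\partial_x^2)$.
\end{definition}

We are interested in the following question.

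\begin{problem}\label{problem}
Suppose that \eqref{qnls} is defocusing. Do all sufficiently regular data, however large, lead to solutions with global spacetime bounds? Do these solutions scatter when $g$ is of short range?
\end{problem}

In the semilinear case $\kappa=0$, the answer is known for pure powers. Nakanishi \cite{Nakanishi} proved scattering in $H^1$ above the quintic power, and Dodson \cite{Dodson} proved scattering in $L^2$ for the quintic equation. The interaction Morawetz inequality of Colliander--Keel--Staffilani--Takaoka--Tao \cite{CKSTT}, in the one-dimensional forms of Colliander--Grillakis--Tzirakis \cite{CGT} and Planchon--Vega \cite{PV}, gives a shorter proof of the first result. These arguments treat the nonlinearity as a perturbation in Strichartz spaces.

This is no longer possible when $\kappa\neq0$. The nonlinearity then contains two derivatives, and the energy does not control the norms in which the large-data local theory is set. For that theory we refer to Poppenberg \cite{Poppenberg}, Lim--Ponce \cite{LP}, and Colin--Jeanjean--Squassina \cite{CJS}; see also \cite{KPV,MMT} for general quasilinear Schr\"odinger equations and \cite{BDD} for Korteweg fluids. Moreover, the nonlinearity in \eqref{film} is cubic, and on the line this is too low an order for Strichartz estimates alone to give scattering.

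The scattering theory for quasilinear equations has accordingly been a small-data theory. De Bouard--Hayashi--Saut \cite{BHS} treated dimensions two and three, and Audiard--Haspot \cite{AH} treated the Euler--Korteweg system near a constant state in dimensions three and higher. On the line, Ifrim and Tataru conjectured that defocusing cubic dispersive equations have global solutions with $L^6_{t,x}$ and bilinear $L^2_{t,x}$ bounds for all small data, localized or not. They proved this for a class of semilinear Schr\"odinger flows in \cite{IT1} and for a class of quasilinear ones in \cite{IT3}. Problem~\ref{problem} asks whether, for \eqref{qnls}, the same behavior persists without smallness. Outside of integrable models, we know of no earlier scattering theorem for a quasilinear Schr\"odinger equation that covers all large data.

We answer both parts of Problem~\ref{problem} under the assumptions above.

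\begin{theorem}\label{main}
Assume \eqref{H1} and \eqref{H2}, and let $u_0\in H^2(\R)$. Then \eqref{qnls} has a global solution $u$ with the following properties.

\textup{(i)} We have the global bounds
\begin{equation}\label{bounds}
\|u\|_{L^\infty_tH^2_x(\R\times\R)}+\big\|\partial_x|u|^2\big\|_{L^2_tH^1_x(\R\times\R)}+\|u\|_{L^6_{t,x}(\R\times\R)}\leq C(\|u_0\|_{H^2}).
\end{equation}

\textup{(ii)} If $g'(0)=0$, there exist $u_\pm\in H^2(\R)$ such that
\[
\lim_{t\to\pm\infty}\|u(t)-U(t)u_\pm\|_{H^s}=0\qquad\text{for every }s<2 .
\]
In particular, $u$ scatters in the energy space.

\textup{(iii)} If $u_0\in H^k(\R)$ for an integer $k\geq3$, then $u\in L^\infty_{\mathrm{loc}}(\R;H^k)$, and $u$ is the only solution in $L^\infty_{\mathrm{loc}}(\R;H^3)$ with this initial datum.
\end{theorem}

For example, every $H^3$ solution of the purely quasilinear cubic equation $iu_t+u_{xx}+u\partial_x^2|u|^2=0$ is global and scatters, with no phase correction.

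\begin{remark}
Some defocusing condition is needed, since \eqref{film} has standing waves for focusing $g$; see \cite{CJS}. The condition $g'(0)=0$ cannot be dropped from (ii), since linear scattering already fails for the cubic semilinear equation \cite{Barab}. We do not prove uniqueness for data that are only in $H^2$, nor convergence in (ii) at the endpoint $s=2$.
\end{remark}

\subsection{Outline of the proof of Theorem \ref{main}}

In Section~\ref{s:notation} we introduce covariant derivatives $\nabla_t$ and $\nabla$, depending on $u$, in terms of which \eqref{qnls} reads
\[
\nabla_tu=i(\nabla^2u-gu).
\]
This is in the spirit of the Hasimoto transform \cite{Hasimoto} and of the moving frames used for Schr\"odinger maps \cite{CSU}. Unlike the Madelung variables, these derivatives remain smooth at the zeros of $u$. They give a short local theory (Section~\ref{s:local}), and they reduce all later computations to identities between a few gauge-invariant densities.

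Section~\ref{s:morawetz} contains three interaction Morawetz inequalities. The first is for the mass density, and the second couples $u$ to a free wave. Both are adaptations of the bilinear virial identities of \cite{PV}, and their constants depend only on $\|u_0\|_{H^1}$. The third, which is the main step, is for the energy density. If $\cN$ denotes the size of $u$ in $L^\infty_tH^2_x$ on an arbitrary interval, it bounds a certain spacetime integral $\cB$ by
\[
\cB\lesssim\cN .
\]
In Section~\ref{s:H2} we construct a modified $H^2$ energy whose total variation is at most $C\cB\cN^{2/3}$. Together, the two estimates give
\[
\cN^2\lesssim1+\|u_0\|_{H^2}^2+\cN^{5/3}.
\]
Correcting energies and densities by higher-order terms, and combining them with interaction Morawetz identities, are ideas from the modified energy method \cite{HITW} and from \cite{IT1,IT3}. In those works the errors are absorbed because the solution is small. Here they are absorbed because they contain a smaller power of $\cB$ or $\cN$ than the main term.

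In Section~\ref{s:global} we show that the $H^2$ bound prevents any loss of regularity, and we construct the solutions. In Section~\ref{s:scattering} we test the quasilinear term against a free wave. After one integration by parts it is controlled by the first two Morawetz inequalities, so it acts as a small forcing term at bounded frequencies. The $H^2$ bound controls the remaining frequencies, and a possible quintic term in $g$ is handled by Dodson's theorem.

\section{Notation and useful lemmas}\label{s:notation}

\subsection{Some notation}
We assume \eqref{H1} and \eqref{H2} throughout. Primes denote derivatives in $\rho$, and we omit the argument $\rho$. We set
\[
\ell:=\frac{a'}{a},\qquad\lambda:=\frac{2\kappa}{1+a},\qquad b:=g'-\ell g,\qquad g_0:=g'(0),
\]
so that $a=1+2\rho\lambda$. Since $(G/\rho)'=\Pi/\rho^2$, condition \eqref{H2} implies $G\geq0$, $g\geq0$, and $g_0\geq0$.

The constants in $\lesssim$, $\sim$, and $O(\cdot)$ may depend on $\kappa$, $g$, and an upper bound for $\|u_0\|_{H^1}$. In Sections~\ref{s:global} and~\ref{s:scattering} they may also depend on an upper bound for $\|u_0\|_{H^2}$. Any further dependence is indicated. The projection $P_{\leq N}$ has a smooth even symbol that equals $1$ on $[-N,N]$ and vanishes outside $[-2N,2N]$. For dyadic $N$ we put $P_N:=P_{\leq N}-P_{\leq N/2}$ and $P_{>N}:=1-P_{\leq N}$.

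\subsection{Covariant derivatives}
Let $u$ be a smooth complex function of several real variables, and let $y$ be one of them. Define
\[
\nabla_y\psi:=a\psi_y-2i\lambda\Im(\bar uu_y)\psi,\qquad L_uw:=w+2\lambda\Re(\bar uw)u .
\]
The real-linear map $L_u:\C\to\C$ is symmetric, with eigenvalues $a$ and $1$. The product rules are
\begin{equation}\label{leibniz}
a\partial_y(\bar\psi\varphi)=\overline{\nabla_y\psi}\,\varphi+\bar\psi\,\nabla_y\varphi,\qquad\nabla_y(c\psi)=(a\partial_yc)\psi+c\nabla_y\psi .
\end{equation}
We abbreviate $\nabla:=\nabla_x$.

\begin{lemma}\label{l:cov}
We have $\nabla_yu=L_uu_y$. For any two variables $y,z$,
\begin{equation}\label{comm}
[\nabla_y,\nabla_z]=2\ell\Big\{\Re(\bar u\nabla_yu)\nabla_z-\Re(\bar u\nabla_zu)\nabla_y-i\Im\big(\overline{\nabla_yu}\,\nabla_zu\big)\Big\},
\end{equation}
and $\nabla_y\nabla_zu=\nabla_z\nabla_yu$. Equation \eqref{qnls} is equivalent to
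\begin{equation}\label{coveq}
\nabla_tu=i(\nabla^2u-gu).
\end{equation}
\end{lemma}

\begin{proof}
All of these statements come from identities between smooth functions of $u$ and its derivatives at a point. By continuity, we may therefore assume that $u=R\exp(i\theta)\neq0$. Then
\[
\nabla_y=a\big(\partial_y+i(a^{-1}-1)\theta_y\big),\qquad\nabla_yu=\exp(i\theta)(aR_y+iR\theta_y)=L_uu_y .
\]
It follows that
\[
[\nabla_y,\nabla_z]=a_y\nabla_z-a_z\nabla_y-ia'(\rho_y\theta_z-\rho_z\theta_y),
\]
which is \eqref{comm}. The right side of \eqref{comm} annihilates $u$, because $\Re(\bar uA)B-\Re(\bar uB)A=iu\Im(\bar AB)$ for $A,B\in\C$. Finally,
\[
\nabla^2u=\exp(i\theta)\big[a(aR_x)_x-R\theta_x^2+ia(2R_x\theta_x+R\theta_{xx})\big]
\]
and $a(aR_x)_x=R_{xx}+(2\kappa\rho_{xx}+\kappa'\rho_x^2)R$. Thus \eqref{coveq} is obtained by solving \eqref{qnls} for $u_t$ and applying $L_u$.
\end{proof}

\subsection{Densities}
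On gauge-invariant quantities we use the derivatives
\[
D:=a\partial_x,\qquad D_t:=a\partial_t .
\]
We write $X\equiv Y$ if $X-Y=DZ$ for some $Z$ that vanishes at spatial infinity. Thus $D_tX\equiv Y$ implies $\frac{d}{dt}\int X\,dx=\int a^{-1}Y\,dx$. We put
\[
q:=\nabla u,\qquad p:=\nabla q-gu,
\]
and define real densities by
\[
r+ij:=\bar uq,\qquad e:=|q|^2,\qquad\mu+i\nu:=\bar up,\qquad\sigma+if:=\bar qp,\qquad n:=|p|^2 .
\]
Here $r=\frac12a\rho_x$, $j=\Im(\bar uu_x)$, and $e=|u_x|^2+\kappa\rho_x^2$. The definitions give
\begin{gather}
\rho e=r^2+j^2,\qquad\rho n=\mu^2+\nu^2,\qquad en=\sigma^2+f^2,\label{moduli}\\
jf=r\sigma-e\mu,\qquad rf=e\nu-j\sigma;\label{products}
\end{gather}
the second line is the identity $(\bar uq)(\bar qp)=e\,\bar up$. By \eqref{leibniz},
\begin{gather}
D\rho=2r,\qquad Dr=e+\mu+g\rho,\qquad Dj=\nu,\qquad De=2\sigma+2gr,\label{space1}\\
D(\mu+i\nu)=\sigma+if+\bar u\nabla p,\qquad D(\sigma+if)=n+g(\mu+i\nu)+\bar q\nabla p.\label{space2}
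\end{gather}
We will also use
\[
\omega:=\Re(\bar q\nabla p)=D\sigma-n-g\mu,\qquad\gamma:=\Im(\bar p\nabla p).
\]

\begin{lemma}[Evolution of the densities]\label{l:dens}
For a smooth solution we have $\nabla_tu=ip$, $\nabla_tq=i\nabla p$, and
\begin{gather}
[\nabla_t,\nabla]=2\ell(-\nu\nabla-r\nabla_t+i\sigma),\label{commt}\\
\nabla_tp=i(\nabla-2\ell r)\nabla p-2\ell\nu p+2i\ell\sigma q-igp+2b\nu u.\label{peq}
\end{gather}
Furthermore,
\begin{align}
D_t\rho&=-2\nu,\qquad D_tr=-D\nu,\qquad D_te=-2Df+2g\nu,\label{t1}\\
D_tj&=D\mu-2\sigma=D(\mu-e+G),\label{tj}\\
D_tf&=D(\omega-n)-2\ell(r\omega+\nu f-\sigma e)-gD\mu-2bj\nu,\label{tf}\\
D_t\sigma&=-(D-2\ell r)(Df-2g\nu)-2\ell\nu\sigma,\label{tsigma}\\
D_tn&=-2(D-2\ell r)\gamma-4\ell\nu n+4\ell\sigma f+4b\mu\nu.\label{tn}
\end{align}
\end{lemma}

\begin{proof}
The formulas for $\nabla_tu$, $\nabla_tq$, and the commutator follow from Lemma~\ref{l:cov}. Applying \eqref{commt} to $q$ gives \eqref{peq}.

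By \eqref{leibniz} and \eqref{space2},
\[
D_t(\bar uq)=-i\bar pq+i\bar u\nabla p=-D\nu+i(D\mu-2\sigma),
\]
while $D_t\rho=-2\Im(\bar up)$ and $D_te=-2\Im(\bar q\nabla p)$. This proves \eqref{t1} and \eqref{tj}. Next, $D_tf=-\frac12Dn+\Im(\bar q\nabla_tp)$, so \eqref{tf} follows from \eqref{peq} and
\[
\Re(\bar q\nabla^2p)=D\omega-\tfrac12Dn-g(D\mu-\sigma).
\]
For \eqref{tsigma}, apply $D_tD=(D-2\ell r)D_t-2\ell\nu D$ to $e-G$, and use $D(e-G)=2\sigma$. For \eqref{tn}, insert \eqref{peq} into $D_tn=2\Re(\bar p\nabla_tp)$.
\end{proof}

In particular, we have the local conservation laws
\begin{equation}\label{laws}
\rho_t+2j_x=0,\qquad j_t+\Sigma_x=0,\qquad(e+G)_t+2f_x=0,
\end{equation}
where $\Sigma:=2e-ar_x+\Pi$. Since $\partial_x\int_0^{\rho}a=2r$ and $\|r\|_1^2\leq M[u]E[u]$, condition \eqref{H1} gives
\begin{equation}\label{H1bound}
\|u(t)\|_\infty+\|u(t)\|_{H^1}+\|q(t)\|_2\lesssim1,\qquad a\sim1 .
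\end{equation}
Thus every smooth function of $\rho$ is bounded, and $g\lesssim\rho$ and $G+\Pi\lesssim\rho^2$.

For $k\geq1$, the difference $\nabla^ku-a^{k-1}L_u\partial_x^ku$ is a sum of products of $m\geq2$ derivatives of $u$, of total order $k$, with coefficients that are smooth in $u$. By Gagliardo--Nirenberg and \eqref{H1bound}, each such product is $O(\|u\|_{H^k}^{\vartheta})$ in $L^2$, where $\vartheta=\frac{k-(m+1)/2}{k-1}<1$. Therefore
\begin{equation}\label{equiv}
1+\|\nabla^ku\|_2\sim_k1+\|u\|_{H^k}.
\end{equation}

\subsection{Spacetime estimates}
Integrating $\partial_x(X^{3/2})$ shows that for nonnegative $X\in L^1\cap H^1$,
\begin{equation}\label{GN}
\|X\|_\infty^3\lesssim\|X\|_1\|X_x\|_2^2,\qquad\|X\|_4^4\lesssim\|X\|_1^2\|X_x\|_2^2 .
\end{equation}
The one-dimensional Strichartz estimate states that if $iv_t+v_{xx}=H$ on an interval containing $t_0$, then
\[
\|v\|_{L^\infty_tL^2_x}+\|v\|_{L^4_tL^\infty_x}\lesssim\|v(t_0)\|_2+\|H\|_{L^{6/5}_{t,x}} .
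\]
By H\"older's inequality, we also have
\begin{equation}\label{interp}
\|v\|_{L^6_{t,x}}\leq\|v\|_{L^4_tL^\infty_x}^{2/3}\|v\|_{L^\infty_tL^2_x}^{1/3}.
\end{equation}

The next statement combines Dodson's theorem \cite{Dodson} with the standard stability lemma for the mass-critical equation; see \cite[Section~3]{KV}. For $g_1=0$ it is the Strichartz estimate.

\begin{lemma}[The quintic equation]\label{l:dodson}
Given $g_1\geq0$ and $A>0$, there exist $L,\eps_0>0$ with the following property. Let $J$ be a compact interval, and let $v\in C_tL^2_x\cap L^6_{t,x}(J\times\R)$ solve $iv_t+v_{xx}=g_1|v|^4v+H$. If $\|v(t_0)\|_2\leq A$ for some $t_0\in J$ and $\|H\|_{L^{6/5}_{t,x}(J\times\R)}\leq\eps_0$, then $\|v\|_{L^6_{t,x}(J\times\R)}\leq L$.
\end{lemma}

\section{Local theory}\label{s:local}

Local results for equations of this type are known \cite{CJS,LP,Poppenberg}. We prove the version that we need, using a parabolic regularization as Ding and Wang \cite{DW} do for Schr\"odinger maps.

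By \eqref{leibniz}, $a^{-m}(\nabla-2m\ell r)\nabla\psi=\nabla(a^{-m}\nabla\psi)$. Hence, if $\nabla_t\psi=\zeta(\nabla-2m\ell r)\nabla\psi+H$ for constants $\zeta\in\C$ and $m\in\R$, then
\begin{equation}\label{weighted}
D_t(a^{-m}|\psi|^2)\equiv a^{-m}\big[-2(\Re\zeta)|\nabla\psi|^2-m\ell(D_t\rho)|\psi|^2+2\Re(\bar\psi H)\big].
\end{equation}

\begin{proposition}\label{p:local}
\textup{(a)} If $u_0\in\bigcap_kH^k$, there is a smooth solution on $[-T,T]$, where $T>0$ depends only on an upper bound for $\|u_0\|_{H^3}$.

\textup{(b)} For $k\geq3$, the $L^\infty_tH^k_x$ norm of a smooth solution on a bounded interval is controlled by its $L^\infty_tH^3_x$ norm, by $\|u_0\|_{H^k}$, and by the length of the interval.

\textup{(c)} Solutions in $L^\infty_{\mathrm{loc}}H^3$ are determined by their initial data.
\end{proposition}

\begin{proof}
By time reversal it suffices to consider $t\geq0$. For $0\leq\eps\leq1$, set $\zeta=i+\eps$ and consider the equation $\nabla_tu=\zeta p$. Along this flow,
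\[
D_t\rho\equiv-2\eps(e+g\rho),\qquad D_t(e+G)\equiv-2\eps n .
\]
So mass and energy do not increase, and \eqref{H1bound} and \eqref{equiv} remain valid.

Let $\psi_k:=\nabla^ku$. We have $\nabla_t\psi_1=\zeta\nabla p$, and by \eqref{comm},
\[
\nabla_t\psi_{k+1}=(\nabla-2\ell r)\nabla_t\psi_k+2\ell\Re(\zeta\bar up)\psi_{k+1}-2i\ell\Im(\bar\zeta\bar pq)\psi_k .
\]
By induction,
\[
\nabla_t\psi_k=\zeta\big(\nabla-2(k-1)\ell r\big)\nabla\psi_k+H_k .
\]
Here $H_k$ is a sum of products of $\psi_0,\dots,\psi_k$ and their conjugates, of total order at most $k+2$, with coefficients that are smooth in $\rho$. Expand such a product in ordinary derivatives. We bound the factors of order at most two in $L^\infty$, and we apply the Gagliardo--Nirenberg inequality to the others, viewed as derivatives of $u_{xx}$. This gives $\|H_k\|_2\leq C(\|u\|_{W^{2,\infty}})\|u\|_{H^k}$. By \eqref{weighted} and \eqref{equiv}, the quantities $y_k:=1+\int a^{1-k}|\psi_k|^2\,dx$ satisfy
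\begin{equation}\label{yk}
\tfrac{d}{dt}y_k\leq C_k(y_3)\,y_k\qquad\text{for }k\geq3,
\end{equation}
uniformly in $\eps$. Taking $\eps=0$ proves (b).

For $\eps>0$, the principal part of the equation is $u_t=aL_u^{-1}\zeta L_uu_{xx}$. Its coefficient matrix has eigenvalues $a(\eps\pm i)$, so the system is parabolic in the sense of Petrowski. It therefore has a smooth local solution, which can be continued as long as its Sobolev norms stay bounded; see \cite[Chapter~15]{Taylor}. By \eqref{yk}, these solutions exist on a common interval determined by $\|u_0\|_{H^3}$, and on it they are bounded in every $H^k$. A subsequence converges locally as $\eps\to0$, which proves (a).

For (c), let $u$ and $u+w$ be two solutions that are bounded in $H^3$, and allow constants to depend on these bounds. Put $\mathcal P(u):=\nabla_tu-i(\nabla^2u-gu)$. This expression is quadratic in $u_x$ and affine in $(u_t,u_{xx})$, with coefficients depending only on $u$. Since $\mathcal P(u)=\mathcal P(u+w)=0$, Taylor's formula gives
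\[
\partial_s\mathcal P(u+sw)\big|_{s=0}=O(|w|+|w_x|^2).
\]
We compute the left side using Lemma~\ref{l:cov} with the additional variable $s$. In terms of $W:=L_uw$, the result is
\[
\nabla_tW=i(\nabla-2\ell r)\nabla W+O(|w|+|w_x|^2).
\]
As $\|w_x\|_4^2\lesssim\|w\|_2\|w_{xx}\|_\infty$, identity \eqref{weighted} yields $\frac{d}{dt}\int a^{-1}|W|^2\,dx\lesssim\|W\|_2^2$. Gronwall's inequality completes the proof.
\end{proof}

\section{The interaction Morawetz inequalities}\label{s:morawetz}

In this section and the next, $u$ is a smooth solution on a compact interval $J\ni0$. Spacetime norms and integrals are taken over $J\times\R$, and no constant depends on $J$.

\subsection{The mass density}

\begin{proposition}\label{p:mass}
We have
\begin{equation}\label{mor0}
\iint r^2+\rho\Pi+\rho^4\,dx\,dt\lesssim1 .
\end{equation}
Moreover, if $N\geq1$ and $v(t)=U(t)P_{\leq N}v_0$, then
\begin{equation}\label{bilinear}
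\|\partial_x(\bar uv)\|_{L^2_{t,x}}\lesssim N^{1/2}\|v_0\|_2 .
\end{equation}
\end{proposition}

\begin{proof}
Let $m_0(t,x):=\int_{-\infty}^x\rho$. By \eqref{laws} and \eqref{moduli},
\[
\frac{d}{dt}\int m_0j\,dx=\int\rho\Sigma-2j^2\,dx=\int2(2+\rho\ell)r^2+\rho\Pi\,dx .
\]
The functional on the left is bounded by \eqref{H1bound}, and $2+\rho\ell\gtrsim1$ by \eqref{H2}. This controls the first two terms in \eqref{mor0}. The third is then controlled by \eqref{GN}.

For \eqref{bilinear}, assume $\|v_0\|_2=1$, so that $\|v_x\|_2+\|v\|_\infty^2\lesssim N$. Put $\rho_v:=|v|^2$, $r_v+ij_v:=\bar vv_x$, and $m_v:=\int_{-\infty}^x\rho_v$. The momentum flux of $v$ is $\Sigma_v:=2|v_x|^2-\partial_xr_v$. The preceding computation, applied to the free equation, gives $\|r_v\|_{L^2_{t,x}}^2\lesssim N$. Next,
\begin{align*}
\frac{d}{dt}\int m_vj+m_0j_v\,dx&=\int\rho_v\Sigma+\rho\Sigma_v-4jj_v\,dx\\
&=\int2|\bar qv+\bar uv_x|^2+2(a+a^{-1}-2)rr_v+(2\ell r^2+\Pi)\rho_v\,dx .
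\end{align*}
The functional on the left is $O(N)$, and so are $\iint|rr_v|$ and $\iint r^2\rho_v$. As $\Pi\geq0$, we obtain $\|\bar qv+\bar uv_x\|_{L^2_{t,x}}^2\lesssim N$. To finish, note that
\[
\partial_x(\bar uv)=\bar qv+\bar uv_x-\lambda\rho_x\bar uv ,
\]
and that the last term is $O(N^{1/2})$ in $L^2_{t,x}$ by \eqref{mor0}.
\end{proof}

\subsection{The energy density}
We define
\begin{gather*}
\cD_1:=|r|+|Dr|+|\nu|,\qquad\cD:=\cD_1+|\sigma|,\qquad\Lambda:=\rho+e,\\
\cB:=1+\iint\cD^2\,dx\,dt,\qquad\cN:=1+\sup_{t\in J}\|p(t)\|_2 .
\end{gather*}
Both $\cB$ and $\cN$ are finite, and $\cN\sim1+\|u\|_{L^\infty_tH^2_x}$ by \eqref{equiv}. Since $\|e_x\|_1\lesssim\|\sigma\|_1+\|r\|_1$, we have
\begin{equation}\label{fixedtime}
\|e(t)\|_\infty\lesssim\cN,\qquad\|e(t)\|_2\lesssim\cN^{1/2},\qquad\|\cD_1(t)\|_2\lesssim\cN .
\end{equation}
Since $|\Lambda_x|\lesssim\cD$ and $\|\Lambda\|_1\lesssim1$, inequality \eqref{GN} gives
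\begin{equation}\label{Lambda}
\|\Lambda\|_{L^3_tL^\infty_x}^3+\iint\Lambda^4\,dx\,dt\lesssim\cB .
\end{equation}

\begin{proposition}\label{p:energy}
We have $\cB\lesssim\cN$.
\end{proposition}

To describe the errors in the proof, set
\[
\Theta:=(\rho\Lambda)^{1/2},\qquad\cR:=(\cD+\Theta\Lambda)\Theta\Lambda,\qquad\delta:=\mu+e=Dr-g\rho .
\]
Then $\rho,|r|,|j|\leq\Theta\leq\Lambda$. We will repeatedly use the following rule. A product of three factors, taken in turn from the lists
\begin{equation}\label{rule}
\{r,\ \nu,\ \sigma,\ \delta,\ \rho\Lambda\},\qquad\{\rho,\ r,\ j\},\qquad\{\rho,\ r,\ j,\ e\},
\end{equation}
is $O(\cR)$. By \eqref{mor0}, \eqref{Lambda}, and H\"older's inequality, $\iint\rho\Lambda^3\lesssim\cB^{3/4}$. Hence
\begin{equation}\label{Rbound}
\iint\cR\,dx\,dt\lesssim\cB^{7/8}.
\end{equation}

The energy flux $f$ does not satisfy a conservation law, and the source terms in \eqref{tf} are too large to be treated as errors. We correct it as follows. Let
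\[
\phi:=a^{-1/2},\qquad\beta:=-\phi'=\tfrac12\ell\phi,\qquad P:=\phi f+\beta je+\tfrac12g_0\rho j .
\]

\begin{lemma}\label{l:P}
We have $P_t+S_x=O(\cR)$, where
\begin{gather*}
S:=\phi(2n-D\sigma)+2\beta(r\sigma+jf)-\beta e\delta+S_0,\\
S_0:=2\phi g\mu+\tfrac12g_0\big[3j^2-r^2-\rho(\mu-e+G)\big].
\end{gather*}
\end{lemma}

\begin{proof}
We have $D\phi=-2\beta r$, $D_t\phi=2\beta\nu$, and $\omega+n=D\sigma-g\mu$. So Lemma~\ref{l:dens} gives
\begin{align*}
D_t(\phi f)&=D[\phi(\omega-n)]-2\beta r(D\sigma-g\mu)-2\beta\nu f+4\beta\sigma e-\phi gD\mu-2\phi bj\nu,\\
D_t(\beta je)&=\beta e(D\mu-2\sigma)-2\beta j(Df-g\nu)-2\beta'\nu je .
\end{align*}
We add these and substitute
\begin{align*}
-2\beta rD\sigma&=-D(2\beta r\sigma)+2\beta\sigma Dr+4\beta'r^2\sigma,\\
\beta eD\mu&=D(\beta e\mu)-2\beta\mu(\sigma+gr)-2\beta're\mu,\\
-2\beta jDf&=-D(2\beta jf)+2\beta\nu f+4\beta'rjf .
\end{align*}
The terms $\beta\nu f$ cancel, as do the terms $\beta gr\mu$. The multiples of $\beta\sigma$ add up to
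\[
2\beta\sigma(Dr-\mu+e)=4\beta\sigma e+2\beta g\rho\sigma=D(\beta e^2)-2\beta're^2+2\beta g(\rho\sigma-2re).
\]
We arrive at the exact identity
\begin{equation}\label{exact}
\begin{aligned}
D_t(\phi f+\beta je)={}&D\big[\phi(\omega-n)-2\beta(r\sigma+jf)+\beta e\delta\big]-\phi gD\mu-2\phi bj\nu\\
&+2\beta'(2r^2\sigma-je\nu-re\delta+2jrf)+2\beta g(\rho\sigma+j\nu-2re).
\end{aligned}
\end{equation}
Since $rf=e\nu-j\sigma$, the second line is $O(\cR)$ by \eqref{rule}.

Both $(\phi g)'$ and $\phi b$ are equal to $g_0+O(\rho)$, and $\mu=\delta-e$. Thus
\[
-\phi gD\mu-2\phi bj\nu=-D(\phi g\mu+g_0j^2)+2g_0r\mu+O(\cR).
\]
On the other hand,
\[
\tfrac12g_0D_t(\rho j)=\tfrac12g_0D\big[\rho(\mu-e+G)-j^2\big]-g_0r(\mu-e+G).
\]
The undifferentiated terms in these two formulas add up to $g_0r(\delta-G)=\frac12g_0D(r^2)+O(\cR)$. Collecting the fluxes, we find $D_tP=-DS+O(\cR)$. Dividing by $a$ gives the lemma.
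\end{proof}

\begin{proof}[Proof of Proposition \ref{p:energy}]
\emph{Step 1: control of $\sigma$.} Let
\[
m_1(t,x):=\int_{-\infty}^x(e+G),\qquad I(t):=\int m_1P\,dx .
\]
Then $0\leq m_1\lesssim1$ and $\partial_tm_1=-2f$. By \eqref{fixedtime}, $|I|\lesssim\cN$. Lemma~\ref{l:P} gives
\[
\frac{dI}{dt}=\int(e+G)S-2fP+O(\cR)\,dx .
\]
Using $en-f^2=\sigma^2$, we expand
\begin{align*}
(e+G)S-2fP={}&2\phi\sigma^2-\phi(e+G)D\sigma\\
&+2\beta(e+G)r\sigma+2\beta Gjf-\beta(e+G)e\delta\\
&+2\phi Gn+(e+G)S_0-g_0\rho jf .
\end{align*}
We treat the three lines in turn.

For the first line, note that $(a\phi)'=a\beta$ and $D(e+G)=2\sigma+4gr$. Integration by parts gives
\[
-\int\phi(e+G)D\sigma\,dx=\int\sigma\big[\phi(2\sigma+4gr)+2\beta r(e+G)\big]\,dx=\int2\phi\sigma^2+O(\cR)\,dx .
\]

For the second line, \eqref{products} gives
\begin{equation}\label{jf}
jf=e^2+r\sigma-e\delta .
\end{equation}
By \eqref{rule}, that line is therefore equal to $-\beta e^2Dr+O(\cR)$. The remaining term is also acceptable, since
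\[
\Big|\int\beta e^2Dr\,dx\Big|=\Big|\int r\,\partial_x(a\beta e^2)\,dx\Big|\lesssim\int|r|e\cD+r^2e^2\,dx\lesssim\int\cR\,dx .
\]

In the third line, we substitute $\mu=\delta-e$ and $j^2=\rho e-r^2$ into $S_0$, and we use \eqref{jf}. This gives
\[
(e+G)S_0=\tfrac12g_0\rho e^2+O(\cR),\qquad-g_0\rho jf=-g_0\rho e^2+O(\cR).
\]
We also have $G\geq0$, $\rho n\geq\mu^2\geq e^2-2e\delta$, and $2\phi G/\rho=g_0\rho+O(\rho^2)$. Hence
\[
2\phi Gn\geq g_0\rho e^2-O(\cR).
\]

Altogether,
\[
\frac{dI}{dt}\geq\int4\phi\sigma^2+\tfrac12g_0\rho e^2-O(\cR)\,dx .
\]
Since $g_0\geq0$, integrating in time and using \eqref{Rbound} yields
\begin{equation}\label{sigma}
\iint\sigma^2\,dx\,dt\lesssim\cN+\cB^{7/8}.
\end{equation}

\emph{Step 2: control of $\nu$.} The Galilean boost $\tilde u(t,x):=\exp(i(x-t))u(t,x-2t)$ is also a smooth solution, and its $H^1$ and $H^2$ norms are comparable to those of $u$. Apart from the phase and the translation, $\tilde q=q+iu$. Its densities, up to the translation, are therefore
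\[
\tilde r=r,\qquad\tilde j=j+\rho,\qquad\tilde e=e+2j+\rho,\qquad\tilde\nu=\nu+2r,\qquad\tilde\sigma=\sigma+\nu+r .
\]
In particular, $\tilde\cB\lesssim\cB$ and $\tilde\cN\lesssim\cN$. Applying \eqref{sigma} to both solutions and using \eqref{mor0}, we obtain
\begin{equation}\label{nu}
\iint\nu^2\,dx\,dt\lesssim\cN+\cB^{7/8}.
\end{equation}

\emph{Step 3: control of $Dr$.} As $\mu-e+G=Dr-2e-\Pi$, Lemma~\ref{l:dens} gives
\[
D_t(rj)=-jD\nu+rD(Dr-2e-\Pi)\equiv\nu^2-(Dr)^2+O(|r|\cD).
\]
Since $\|rj\|_1\lesssim1$, it follows from \eqref{mor0} that
\[
\iint(Dr)^2\,dx\,dt\lesssim\iint\nu^2\,dx\,dt+\cB^{1/2}.
\]
Combining this with \eqref{mor0}, \eqref{sigma}, and \eqref{nu}, we get $\cB\lesssim\cN+\cB^{7/8}$. The proposition follows by Young's inequality.
\end{proof}

\section{The uniform $H^2$ bound}\label{s:H2}

\begin{proposition}\label{p:H2}
We have $\cB\lesssim\cN\lesssim1+\|u_0\|_{H^2}$.
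\end{proposition}

\begin{proof}
Let $\chi:=\ell/a$, and define the modified energy
\[
\cE_2(t):=\int a^{-1}n+4\chi r\sigma+\chi e^2+g_0j^2\,dx .
\]
Since $|r\sigma|\lesssim e|p|$, we see from \eqref{fixedtime} that
\begin{equation}\label{coercive}
\cE_2(t)=\int a^{-1}|p(t)|^2\,dx+O(\cN^{3/2}).
\end{equation}
We will show that
\begin{equation}\label{dE}
\Big|\frac{d\cE_2}{dt}\Big|\lesssim\int\cQ\,dx,\qquad\text{where}\quad\cQ:=e\cD_1^2+\cD^2+\Lambda^4 .
\end{equation}
This suffices. Indeed, by \eqref{fixedtime} and \eqref{Lambda},
\[
\iint e\cD_1^2\,dx\,dt\leq\|e\|_{L^3_tL^\infty_x}\|\cD_1\|_{L^3_tL^2_x}^2\lesssim\cB^{1/3}(\cN\cB)^{2/3}.
\]
So $\iint\cQ\lesssim\cB\cN^{2/3}\lesssim\cN^{5/3}$ by Proposition~\ref{p:energy}. With \eqref{coercive}, this gives $\cN^2\lesssim1+\|u_0\|_{H^2}^2+\cN^{5/3}$, which implies the result.

In proving \eqref{dE}, we write $X\simeq Y$ if $X\equiv Y+O(\cQ)$. Note that $\cQ$ controls $e^{1/2}\cD_1\cD$ and $\Lambda^2\cD$. We also have
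\[
|r|+|j|\lesssim\min(e^{1/2},\Lambda),\qquad|\mu|+r^2\lesssim\cD_1+\Lambda,\qquad|rf|\leq e\cD_1+|j|\cD,
\]
the last by \eqref{products}. Consequently, each of the expressions
\begin{equation}\label{harmless}
r\nu\sigma,\qquad r^2\nu,\qquad\nu Dr,\qquad\rho\mu\nu,\qquad\nu\Lambda^2,\qquad rf(\cD_1+\Lambda)
\end{equation}
is $O(\cQ)$. We now differentiate the four terms of $\cE_2$.

\emph{The first term.} By \eqref{tn} and $b/a=g_0+O(\rho)$,
\begin{equation}\label{E-a}
\begin{aligned}
D_t(a^{-1}n)&=-2D(a^{-1}\gamma)-2\chi\nu n+4\chi\sigma f+4a^{-1}b\mu\nu\\
&\simeq-2\chi\nu n+4\chi\sigma f+4g_0\mu\nu .
\end{aligned}
\end{equation}

\emph{The second term.} Put $\chi_1:=\chi'+\chi\ell$. By \eqref{t1} and \eqref{tsigma},
\begin{align*}
D_t(\chi r\sigma)&\equiv-\chi\sigma D\nu+(\chi Dr+2\chi_1r^2)(Df-2g\nu)-2\chi_1r\nu\sigma\\
&\simeq-\chi\sigma D\nu-\chi fD^2r\\
&\simeq-\chi(\sigma D\nu+fD\mu)-2\chi\sigma f .
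\end{align*}
In the second line we moved the derivative off $f$ and used \eqref{harmless}. In the third we used $D^2r=D\mu+2\sigma+O(\rho|r|)$.

Let $Z:=\Im(\bar qp\,\bar u\nabla p)$. By \eqref{space2} and \eqref{leibniz},
\begin{align*}
\sigma D\nu+fD\mu&=2\sigma f+Z,\\
D(\sigma\nu+f\mu)=D\Im(\bar u\bar qp^2)&=2\sigma f+\nu n+2g\mu\nu+2Z .
\end{align*}
Eliminating $Z$ gives
\[
\sigma D\nu+fD\mu=\sigma f-\tfrac12\nu n-g\mu\nu+\tfrac12D(\sigma\nu+f\mu).
\]
Moreover, $\chi D(\sigma\nu+f\mu)\equiv-2\chi'r(\sigma\nu+f\mu)\simeq0$. Therefore
\begin{equation}\label{E-b}
D_t(4\chi r\sigma)\simeq2\chi\nu n-12\chi\sigma f .
\end{equation}

\emph{The last two terms.} By \eqref{t1}, \eqref{tj}, and \eqref{harmless},
\begin{gather}
D_t(\chi e^2)\simeq-4\chi eDf\equiv8\chi\sigma f+8(\chi'e+\chi g)rf\simeq8\chi\sigma f,\label{E-c}\\
D_t(g_0j^2)\equiv-2g_0\nu(2\mu-Dr+g\rho+G)\simeq-4g_0\mu\nu.\label{E-d}
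\end{gather}
The right sides of \eqref{E-a}--\eqref{E-d} add up to zero, which proves \eqref{dE}.
\end{proof}

\section{Global solutions}\label{s:global}

From now on, constants may depend on $\|u_0\|_{H^2}$. The local theory requires control of $\|u\|_{H^3}$. To pass from $H^2$ to $H^3$, we use one more modified energy.

\begin{proposition}\label{p:H3}
Every smooth solution satisfies $\|u(t)\|_{H^3}\lesssim\exp(C|t|)(1+\|u_0\|_{H^3})$.
\end{proposition}

\begin{proof}
By Proposition~\ref{p:H2}, $\|q\|_\infty+\|p\|_2\lesssim1$. Let $w:=\nabla p$ and $h:=|w|+|p|^2+|p|$. From \eqref{peq}, \eqref{commt}, and \eqref{space2},
\begin{align*}
\nabla_tp&=i\nabla w+O(h),\\
\nabla_tw&=i(\nabla-4\ell r)\nabla w-2i\ell\mu w-4\ell\nu w-2\ell\Im(\bar uw)p+O(h).
\end{align*}
In this proof, $X\simeq Y$ means $X\equiv Y+O(h^2)$. Put
\[
\eta:=\Re(\bar pw)=\tfrac12Dn,\qquad A:=\nu|w|^2,\qquad B:=\eta\Im(\bar uw).
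\]
Identity \eqref{weighted} with $m=2$ gives
\begin{equation}\label{E3-a}
D_t(a^{-2}|w|^2)\simeq-4c(A+B),\qquad c:=\ell a^{-2}.
\end{equation}
We have $\gamma\Re(\bar uw)-\eta\Im(\bar uw)=\Im(\bar pw\,u\bar w)=-A$. So \eqref{space2} implies
\[
\gamma D\mu\simeq B-A,\qquad\eta D\nu\simeq B ,
\]
and these two relations hold pointwise, with no exact derivative discarded.

Using $\Re(\bar p\nabla w)=D\eta-|w|^2$, we compute
\begin{align*}
D_t\gamma&=D(D\eta-2|w|^2)-4\ell rD\eta+O(h^2),\\
D_t\mu&=-D\Im(\bar uw)+O(h),\qquad D_tn=-2D\gamma+O(|p|h).
\end{align*}
For any smooth function $\tilde c$ of $\rho$, we have $\tilde c\,rjD\eta\equiv-\eta D(\tilde c\,rj)\simeq0$. Therefore
\begin{align*}
D_t(cj\gamma)&\simeq c\big(\gamma D\mu+\eta D\nu+2\nu|w|^2\big)\simeq c(A+2B),\\
D_t(c\mu n)&\simeq c\big(2\eta\Im(\bar uw)+2\gamma D\mu\big)\simeq c(4B-2A).
\end{align*}
Comparing with \eqref{E3-a}, we see that
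\[
\cE_3:=\int a^{-2}|w|^2+3cj\gamma-\tfrac12c\mu n\,dx\qquad\text{satisfies}\qquad\Big|\frac{d\cE_3}{dt}\Big|\lesssim\int h^2\,dx .
\]
Since $Dn=2\eta$, we have $\|p\|_\infty^2\lesssim\|w\|_2$. Thus $\int h^2\,dx\lesssim1+\|w\|_2^2$, and the two corrections in $\cE_3$ are $O(1+\|w\|_2)$. Gronwall's inequality and \eqref{equiv} complete the proof.
\end{proof}

By Propositions~\ref{p:local} and~\ref{p:H3}, every $u_0\in\bigcap_kH^k$ gives a global smooth solution. For this solution, the bounds of Sections~\ref{s:morawetz} and~\ref{s:H2} hold with $J=\R$.

Now let $u_0\in H^2$, and consider the smooth solutions with data $P_{\leq N}u_0$. They are bounded in $L^\infty_tH^2_x$ uniformly in $N$, and their time derivatives are bounded in $L^\infty_tL^2_x$. By the Arzel\`a--Ascoli theorem, a subsequence converges locally uniformly, together with the first spatial derivatives, and also weak-$*$ in $L^\infty_tH^2_x$. Since \eqref{qnls} is affine in $u_{xx}$, the limit $u$ is a global solution with datum $u_0$. By lower semicontinuity, it satisfies \eqref{mor0} and \eqref{bilinear} on $\R\times\R$.

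The limit also inherits the first two bounds in \eqref{bounds}, because $\rho_{xx}=2a^{-2}(Dr-2\ell r^2)$ and $r$ is bounded. If $u_0\in H^k$ with $k\geq3$, then the approximations are bounded in $H^k$ on bounded time intervals. Together with Proposition~\ref{p:local}(c), this proves Theorem~\ref{main}(iii).

If $g_0>0$, then $\Pi=\frac12g_0\rho^2+O(\rho^3)$, so that $\rho^3\lesssim\rho\Pi+\rho^4$. In this case the $L^6_{t,x}$ bound follows from \eqref{mor0}, and Theorem~\ref{main} is proved.

\section{Scattering}\label{s:scattering}

It remains to prove the $L^6_{t,x}$ bound and scattering when $g_0=0$. In this case $g=g_1\rho^2+O(\rho^3)$ with $g_1\geq0$. Let $u$ be the solution constructed above, and write the equation as
\[
iu_t+u_{xx}=gu-F,\qquad F:=(2\kappa\rho_{xx}+\kappa'\rho_x^2)u .
\]
For an interval $J$, put $\eps(J):=\|\rho_x\|_{L^2_{t,x}(J\times\R)}$. By \eqref{mor0},
\begin{equation}\label{finite}
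\eps(\R)+\|u\|_{L^8_{t,x}(\R\times\R)}\lesssim1 .
\end{equation}

\begin{lemma}[The quasilinear term]\label{l:F}
For $J=[t_0,t_1]$ and $N\geq1$, let
\[
z_N(t):=\int_{t_0}^tU(t-s)P_{\leq N}F(s)\,ds .
\]
Then
\[
\|z_N\|_{L^\infty_tL^2_x(J\times\R)}+\|z_N\|_{L^4_tL^\infty_x(J\times\R)}\lesssim N^{1/2}\eps(J).
\]
\end{lemma}

\begin{proof}
Let $v(t)=U(t)P_{\leq N}v_0$ with $\|v_0\|_2=1$. Integration by parts gives
\[
\int F\bar v\,dx=-\int2\kappa\rho_x\,\partial_x(u\bar v)+\kappa'\rho_x^2u\bar v\,dx .
\]
We estimate the first term by \eqref{bilinear} and the second by $\|v\|_\infty\lesssim N^{1/2}$. By duality, $\Phi(t):=U(-t)z_N(t)$ satisfies
\begin{equation}\label{increment}
\|\Phi(t)-\Phi(s)\|_2\lesssim N^{1/2}\eps([s,t])\qquad\text{for }s<t .
\end{equation}
This is the $L^\infty_tL^2_x$ bound.

The other bound follows by the argument behind the embedding $V^2\subset U^4$; see \cite{KT}. We may assume $\eps(J)>0$. Choose nested partitions of $J$ into $2^k$ intervals, on each of which $\eps$ takes the value $2^{-k/2}\eps(J)$. Let $\Phi_k$ be the step function that agrees with $\Phi$ at the left endpoint of each of these intervals. Then $\Phi_0=0$, and $\Phi_k\to\Phi$ in $L^\infty_tL^2_x$ by \eqref{increment}. The difference $\Phi_k-\Phi_{k-1}$ is constant on each of the $2^k$ intervals, with $L^2$ norm $O(2^{-k/2}N^{1/2}\eps(J))$. Applying the Strichartz estimate on each interval, we get
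\[
\|U(t)(\Phi_k-\Phi_{k-1})\|_{L^4_tL^\infty_x}\lesssim2^{k/4}\,2^{-k/2}N^{1/2}\eps(J).
\]
We sum over $k\geq1$.
\end{proof}

\begin{proposition}\label{p:L6}
We have $\|u\|_{L^6_{t,x}(\R\times\R)}\lesssim1$.
\end{proposition}

\begin{proof}
Let $L$ and $\eps_0$ be given by Lemma~\ref{l:dodson}, with $A$ an upper bound for $\|u\|_{L^\infty_tL^2_x}$. We will choose $N$ large and then $\tau$ small, both depending only on $\|u_0\|_{H^2}$. By \eqref{finite}, the real line is a union of $O(\tau^{-8})$ intervals on which
\begin{equation}\label{smallJ}
\eps(J)+\|u\|_{L^8_{t,x}(J\times\R)}\leq\tau .
\end{equation}
It is therefore enough to show that $\|u\|_{L^6_{t,x}(J\times\R)}\leq L+1$ for each compact $J=[t_0,t_1]$ satisfying \eqref{smallJ}. By continuity in $t_1$, we may assume that this norm is at most $L+2$. All norms below are over $J\times\R$.

As $|gu|\lesssim|u|^5$, the Strichartz estimate and Lemma~\ref{l:F} give $\|P_Ku\|_{L^4_tL^\infty_x}\lesssim K^{1/2}$ for dyadic $K\geq2$. The uniform $H^2$ bound gives $\|P_Ku\|_{L^\infty_tL^2_x}\lesssim K^{-2}$. Interpolating by \eqref{interp} and summing, we obtain
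\begin{equation}\label{high}
\|P_{>K}u\|_{L^6_{t,x}}\lesssim K^{-1/3}.
\end{equation}

Set $v:=P_{\leq N}u-iz_N$. By \eqref{high}, \eqref{interp}, and Lemma~\ref{l:F},
\begin{equation}\label{close}
\|u-v\|_{L^6_{t,x}}\lesssim N^{-1/3}+N^{1/2}\tau .
\end{equation}
We require the left side to be at most $1$. We have $\|v(t_0)\|_2\leq A$ and $iv_t+v_{xx}=g_1|v|^4v+H$, where
\[
H=P_{\leq N}(gu-g_1|u|^4u)-g_1P_{>N}(|u|^4u)+g_1(|u|^4u-|v|^4v).
\]
In $L^{6/5}_{t,x}$, the first term is bounded by $C\|u\|_{L^{42/5}_{t,x}}^7\lesssim\tau^{20/3}$. The second term would vanish if $u$ were replaced by $P_{\leq N/16}u$, so it is $O(N^{-1/3})$ by \eqref{high} and H\"older's inequality. The third term is controlled by \eqref{close}. Choosing first $N$ and then $\tau$, we can arrange that $\|H\|_{L^{6/5}_{t,x}}\leq\eps_0$. Lemma~\ref{l:dodson} now gives $\|v\|_{L^6_{t,x}}\leq L$, and hence $\|u\|_{L^6_{t,x}}\leq L+1$.
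\end{proof}

\begin{proof}[End of the proof of Theorem \ref{main}]
Proposition~\ref{p:L6} completes the proof of (i). For (ii), let $J=[t_0,t_1]$ and $N\geq1$. By the Duhamel formula, Lemma~\ref{l:F}, the Strichartz estimate, and the $H^2$ bound,
\[
\|U(-t_1)u(t_1)-U(-t_0)u(t_0)\|_2\lesssim N^{1/2}\eps(J)+\|u\|_{L^6_{t,x}(J\times\R)}^5+N^{-2}.
\]
For fixed $N$, the first two terms tend to zero as $t_0,t_1\to+\infty$, and likewise as $t_0,t_1\to-\infty$. Since $N$ is arbitrary, $U(-t)u(t)$ converges in $L^2$ to limits $u_\pm$ as $t\to\pm\infty$. This family is bounded in $H^2$. Hence $u_\pm\in H^2$, and by interpolation the convergence holds in $H^s$ for every $s<2$.
\end{proof}

\end{document}
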